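\documentclass[11pt,twoside]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\F}{\mathcal{F}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\sprod}[2]{\left\langle #1,#2 \right\rangle}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\Tr}{\operatorname{Tr}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{\bf Radiative Decay and Absence of Anderson Localization for a
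Lattice Electron in Quantum Electrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An electron on $\Z^d$, $d\leq 3$, with band velocity below the speed of
light is coupled to the quantized Maxwell field on $\R^3$, without
infrared cutoff or dipole approximation. For every nonzero charge and
every bounded potential without a period we prove that the spectrum is
absolutely continuous apart from a possible ground state, and that at
large times the electron density is, locally, a multiple of the ground
state density. Stationary random potentials have no ground state. Hence
radiation destroys Anderson localization at zero temperature: for all
strengths of disorder and coupling, and in every initial state, the
probability of finding the electron in a given finite set tends to zero.
The proofs rest on an abstract theorem which says that a state unable to
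emit soft photons cannot be lowered in energy by the hopping operators.
\end{abstract}

\section{Introduction}

Two mechanisms can hold an electron in a bounded region. One is lack of
energy. Griesemer \cite{G} showed that this mechanism survives the
coupling to quantized radiation, whatever its strength: below the
ionization threshold all states are exponentially localized. The other is
interference. In a strongly disordered potential the electron is localized
at all energies, although energy conservation would let it go anywhere
\cite{And,FSp,AM}. We prove that the second mechanism does not survive,
however weak the coupling.

This will follow from two statements that have nothing to do with
randomness. Matter coupled to radiation is expected to have no stationary
state other than the ground state, and every state is expected to end with
the electron either in the ground state or far away; see
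\cite[Section~2.3]{Grev}. We establish both for a tight-binding electron.
Its Hamiltonian on $\ell^2(\Z^d)\otimes\F$, where $\Z^d\subset\R^3$ and
$\F$ is the photon Fock space, is
\[
  H=-J\sum_{|x-y|=1}|y\rangle\langle x|\otimes
  \exp\Big(i\sqrt\alpha\int_x^yA\cdot dl\Big)+V+H_f .
\]
Here $A$ is the quantized vector potential with an arbitrary ultraviolet
cutoff, and $H_f$ is the field energy. We assume that the largest band
velocity, $2J\sqrt d$, is less than the speed of light, which is $1$, and
that $V$ is bounded and has no period. Let $P_x$ project the electron onto
the site $x$. For \emph{every} $\alpha>0$ we show that
\begin{equation}\label{int:spec}
  \H_{\rm sing}(H)=\ker\big(H-\inf\sigma(H)\big),
\end{equation}
a space of dimension at most one, and that for every unit vector $\Psi$
there are numbers $p(t)\in[0,1]$ with
\begin{equation}\label{int:dyn}
  \|P_xe^{-itH}\Psi\|^2-p(t)\rho_0(x)\to0
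  \qquad(t\to\infty,\ x\in\Z^d).
\end{equation}
In \eqref{int:dyn}, $\rho_0$ is the electron density of the ground state,
and $\rho_0=0$ if there is none. For a stationary random potential there
is almost surely none. The spectrum is then purely absolutely continuous,
and
\begin{equation}\label{int:deloc}
  \lim_{t\to\infty}\sum_{|x|\leq R}\|P_xe^{-itH}\Psi\|^2=0
  \qquad\text{for all $\Psi$ and $R$.}
\end{equation}
No photons need be present initially. Note that \eqref{int:deloc} is not a
consequence of absolute continuity, which the photons alone could produce.
The results are limited to one spinless electron on a lattice. We obtain
no rate in \eqref{int:deloc}, and we do not prove that $p(t)$ converges.

The proof has an abstract and a concrete part. The abstract part starts
from a state whose amplitudes for the emission of any number of soft
photons vanish. We group the photons into clusters of total momentum zero
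and continue analytically in their frequencies, keeping the energy and
momentum of each cluster fixed. Because no complex momentum is transferred
in total, no spatial decay of the state is needed. This is essential,
since for random potentials the bound of \cite{G} is not available. At
high frequency each cluster acts as a single instantaneous hop. Liouville's
theorem separates the possible orders of these hops, and it follows that
no sequence of hops lowers the energy. In the concrete part we verify the
hypothesis for vectors in the singular subspace, and for arbitrary vectors
in the limit $t\to\infty$. The absence of periods ensures that the hops
generate enough operators to identify the state.

Earlier results on the absence of excited eigenvalues and singular
continuous spectrum \cite{BFS,BFSS,DJ,FGSig} require small coupling and,
near excited levels, a Fermi golden rule condition. They do not apply to
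dense point spectrum. At arbitrary coupling, Georgescu, G\'erard and
M{\o}ller \cite{GGM} proved local finiteness of the point spectrum and a
limiting absorption principle for confined, linearly coupled systems; this
does not exclude excited eigenvalues. Relaxation to the ground state
without infrared cutoff is known for weakly coupled spin-boson models
\cite{DK,DGK}; see \cite{FaS} for conditional results on atoms. For
disordered systems, Fr\"ohlich and Schenker \cite{FSch} showed that thermal
noise, described by a Lindblad generator, destroys localization. In the
opposite direction, Mavi and Schenker \cite{MS} proved that localization
persists, at bounded energy and small hopping, for a particle coupled to
oscillators of a fixed positive frequency. Hopping assisted by soft bosons
is an old idea in physics \cite{MA}, but we know of no previous proof of
\eqref{int:deloc} for a Hamiltonian model of this kind. The coupling by
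Peierls phases is standard; see e.g.\ \cite{Miyao}. Our analytic
continuation is modeled on the crossing property of quantum field theory
\cite{BEG}. Other borrowed ideas are credited where they are used.

The abstract theorem is proved in Section~\ref{sec:abs}. The model and the
main results are stated in Section~\ref{sec:qed}, and the proofs are
completed in Section~\ref{sec:proofs}. Two appendices contain auxiliary
estimates and the uniqueness of the ground state.

\section{The Abstract Theorem}\label{sec:abs}

Let $d\in\{1,2,3\}$ and $\B=\{\pm e_1,\dots,\pm e_d\}\subset\R^3$, and fix
$J$ and $v$ with $0<2J\sqrt d<v<1$. There is a $\kappa_0>0$ such that
\begin{equation}\label{eq:speed}
  J\sum_{\ell\in\B}|e^{-\kappa\cdot\ell}-1|
  =2J\sum_{\mu=1}^d\sinh|\kappa_\mu|\leq v|\kappa|
  \qquad(\kappa\in\R^3,\ |\kappa|\leq\kappa_0).
\end{equation}
Let $\X$ be a complex Banach space, $e^{itL}$ a strongly continuous group
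of isometries of $\X$, and $\psi\in D(L)$ a vector with $L\psi=0$. Let
$U_\ell$, $\ell\in\B$, be linear isometries of $\X$ and put
\[
  L(K)=L-J\sum_{\ell\in\B}(e^{iK\cdot\ell}-1)U_\ell,\qquad K\in\C^3 .
\]

A unit vector in $\R^3$ is called \emph{generic} if none of its components
vanishes. A \emph{photon family} is a finite family $(n_i,\eps_i)_{i\in\I}$
of generic unit vectors $n_i$ and real vectors $\eps_i\perp n_i$.
Repetitions are allowed. Given frequencies $z\in\C^{\I}$ and a set
$S\subset\I$ we write
\[
  \Omega_S=\sum_{i\in S}z_i,\qquad K_S=\sum_{i\in S}z_in_i,\qquad
  \gamma_S(\ell)=\prod_{i\in S}\frac{\eps_i\cdot\ell}{n_i\cdot\ell}
  \big(1-e^{-iz_in_i\cdot\ell}\big).
\]
We make two assumptions.
\begin{itemize}
\item[(i)] For each $K\in\R^3$, $iL(K)$ generates a strongly continuous
group of isometries.
\item[(ii)] There is a $\Lambda>0$ with the following property. For every
photon family there are functions
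$G_S\in C^\infty((0,\Lambda)^{\I};\X)$, $S\subset\I$, with values in
$D(L)$, such that $G_\emptyset=\psi$ and
\begin{equation}\label{eq:hier}
  \big(L(K_S)+\Omega_S\big)G_S=\Phi_S:=
  J\sum_{\ell\in\B}e^{iK_S\cdot\ell}U_\ell
  \sum_{\emptyset\neq T\subset S}\gamma_T(\ell)\,G_{S\setminus T}.
\end{equation}
\end{itemize}
In the application, \eqref{eq:hier} is the pull-through formula, and the
smoothness of $G_S$ expresses that no photons are far from the electron.

With $\hat\ph(t)=\int e^{its}\ph(s)\,ds$, let
\[
  \X_+=\Big\{u\in\X:\ \int\hat\ph(t)e^{itL}u\,dt=0\ \text{ for all }
  \ph\in C_0^\infty(0,\infty)\Big\}.
\]
This is the spectral subspace of $L$ for $[0,\infty)$ in the sense of
Arveson \cite{Arv}. It is closed, it is invariant under $e^{itL}$, and it
contains $\psi$.

\begin{theorem}[Positivity of the energy]\label{thm:abs}
Assume (i) and (ii). Let $\Y$ be the smallest closed subspace of $\X$ that
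contains $\psi$ and is invariant under all $U_\ell$ and all $e^{itL}$.
Then $\Y\subset\X_+$.
\end{theorem}

Three lemmas prepare the proof.

\begin{lemma}\label{lm:res}
For $\Rea z>0$ the restriction of $L+z$ to $\X_+$ has an inverse $R(z)$
with $\|R(z)\|\leq1/|z|$, and $zR(z)\to1$ strongly as $z\to+\infty$.
\end{lemma}

\begin{proof}
For $u\in\X_+$ the bounded function $t\mapsto e^{itL}u$ has no negative
frequencies. Its Poisson integral $u(t)\in\X_+$ is therefore holomorphic
for $\Ima t>0$. It is continuous and bounded by $\|u\|$ for $\Ima t\geq0$.
Put $R(z)u=z^{-1}\int_0^\infty e^{-r}u(ir/z)\,dr$ for $\Rea z\geq0$,
$z\neq0$. For imaginary $z$ this is the Laplace formula for $(L+z)^{-1}u$.
By uniqueness of analytic continuation the two agree for all non-real $z$
in the half-plane. The case $z>0$ follows because $L$ is closed. The
remaining claims can be read off the formula.
\end{proof}

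For $w\in\R^m$ and $A\subset\{1,\dots,m\}$ let $w_A=\sum_{j\in A}w_j$.

\begin{lemma}\label{lm:div}
Let $Q\subset\R^m$ be open, let $A\neq\emptyset$, and let $\E$ be the
Fr\'echet space $C^\infty(Q;\X)$. Consider $L+w_A$ on the set of
$D(L)$-valued $F\in\E$ with $LF\in\E$. This operator is injective, its
range is closed, and its inverse is continuous on the range. If $m=1$ and
$\Phi$ is in the range, then
\begin{equation}\label{eq:shell}
  \int e^{itL}\,\widehat{\ph\Phi}(t)\,dt=0
  \qquad\text{for all }\ph\in C_0^\infty(Q).
\end{equation}
\end{lemma}

\begin{proof}
Use $s=w_A$ as a coordinate in place of one $w_j$, $j\in A$, and take
Fourier transforms in $s$. If $(L+s)F=\Phi$ and $\ph\in C_0^\infty(Q)$, then
$\partial_t\big(e^{itL}\widehat{\ph F}\big)=ie^{itL}\widehat{\ph\Phi}$.
Both transforms decrease rapidly. This gives \eqref{eq:shell} and
\[
  \widehat{\ph F}(t)=-i\int_t^{\pm\infty}e^{i(r-t)L}\widehat{\ph\Phi}(r)\,dr .
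\]
Choose the sign to be that of $t$. The formula may be differentiated in
the remaining coordinates, so each $C^k$-norm of $\ph F$ is bounded by a
multiple of some $C^{k'}$-norm of $\ph\Phi$. Since $L$ is closed, all
claims follow.
\end{proof}

Let $\mathcal C=\{(\Omega,K)\in\R\times\R^3:|\Omega|>v|K|\}$. This open
double cone contains every nonzero vector with $|K|\leq|\Omega|$.

\begin{lemma}\label{lm:cluster}
Let $\beta>0$. For every sufficiently large $r$ there are generic unit
vectors $n_1,\dots,n_r$, weights $b_i\in(0,\beta)$ and real numbers $c_i$
such that
\[
  \sum_{i=1}^rb_i(1,n_i)=(1,0),\qquad\sum_{i=1}^rc_i(1,n_i)=0,\qquad
  \sum_{i\in S}c_i(1,n_i)\in\mathcal C
\]
for all nonempty proper subsets $S$ of $\{1,\dots,r\}$.
\end{lemma}

\begin{proof}
Take a generic $n$, a unit vector $n'\perp n$ and a small $\delta>0$. Set
\[
  n_1=n,\quad n_{2,3}=\frac{n\pm\delta n'}{\sqrt{1+\delta^2}},\qquad
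  c_1=2,\quad c_2=c_3=-\sqrt{1+\delta^2}.
\]
Then $\sum_{i\leq3}c_i(1,n_i)=(-\sigma,0)$ with $0<\sigma\leq\delta^2$.
Choose $n_4,\dots,n_r$ among the six vectors $\pm n_1,\pm n_2,\pm n_3$,
using each more than $1/\beta$ times. For each of the six directions,
distribute the total $c$-weight $\sigma/6$ equally among the indices
$i\geq4$ with that direction, and the total $b$-weight $1/6$ equally among
all indices with that direction. The two identities then hold.

If $S$ misses $\{1,2,3\}$, its sum has $|K|\leq\Omega\neq0$. If $S$
contains $\{1,2,3\}$, its sum is minus that of its complement. In the
other cases the sum is within $O(\delta)$ of $\pm(1,n)$ or $\pm2(1,n)$. So
it lies in $\mathcal C$ in all cases, once $\delta$ is small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:abs}]
We call the operators $U_{e_\mu}\pm U_{-e_\mu}$, $\mu\leq d$,
\emph{letters}. They have the same span as the $U_\ell$. Fix letters
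$Y_1,\dots,Y_m$, where $Y_j$ belongs to the axis $\mu_j$. Fix also an open
interval $I$ with compact closure in $(0,\infty)$, and let
$\E=C^\infty(I^m;\X)$.

For each $j$ choose a cluster $(n_i,b_i,c_i)_{i\in\I_j}$ as in
Lemma~\ref{lm:cluster}, with $\beta=\Lambda/(2\sup I)$ and with
$(-1)^{|\I_j|}$ equal to the sign in $Y_j$. For $i\in\I_j$ put
$\eps_i=n_i\times e_{\nu(i)}$, where $\nu$ maps $\I_j$ onto
$\{1,2,3\}\setminus\{\mu_j\}$. Let $\I$ be the disjoint union of the
clusters. A subset of $\I$ is \emph{complete} if it has the form
$\I_A=\bigcup_{j\in A}\I_j$, and \emph{broken} otherwise. Multiply the
numbers $c_i$, $i\in\I_j$, by $\epsilon^j$. If $\epsilon>0$ is small, then
\begin{equation}\label{eq:cone}
  \sum_{i\in S}c_i(1,n_i)\in\mathcal C\qquad\text{for all broken }S,
\end{equation}
because the first cluster that is split by $S$ dominates the sum. We use
the frequencies
\[
  z_i=b_iw_j+c_i\zeta\qquad(i\in\I_j,\ w\in I^m,\ \zeta=\xi+i\eta\in\C).
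\]
They lie in $(0,\Lambda)$ for $\zeta\in(-\delta,\delta)$, with some
$\delta>0$. For $S=\I_A$ we have $K_S=0$ and $\Omega_S=w_A$, whatever the
value of $\zeta$. For broken $S$, assumption (i), \eqref{eq:speed},
\eqref{eq:cone} and a Neumann series give
\begin{equation}\label{eq:resbound}
  \big\|(L(K_S)+\Omega_S)^{-1}\big\|
  \leq\big(|\Ima\Omega_S|-v|\Ima K_S|\big)^{-1}\leq C/|\eta|
  \qquad(0<|\eta|<\eta_0),
\end{equation}
where $\eta_0$ is so small that all $|\Ima K_S|\leq\kappa_0$.

\medskip
{\bf Step 1.} Each $G_S$, regarded as an $\E$-valued function of
$\zeta\in(-\delta,\delta)$, extends holomorphically to the connected open
set $D=\{0<|\eta|<\eta_0\}\cup(-\delta,\delta)$, and \eqref{eq:hier} holds
on $D$.

\emph{Proof of Step 1.} We use induction on $|S|$, so that $\Phi_S$ is
holomorphic on $D$.

Let $S=\I_A\neq\emptyset$. For real $\zeta\in D$, $\Phi_S$ lies in the
range of $L+w_A$, which is closed by Lemma~\ref{lm:div}. By the
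Hahn--Banach theorem and the identity theorem it lies in this range for
all $\zeta\in D$. Then $(L+w_A)^{-1}\Phi_S$ is the desired extension.

Let $S$ be broken and write $T=L(K_S)+\Omega_S$. For $\eta\neq0$ define
$G_S=T^{-1}\Phi_S$, which is holomorphic. For $|\xi|<\delta$ let
\[
  G^{(N)}(w,\xi+i\eta)=\sum_{l\leq N}\frac{(i\eta)^l}{l!}\,
  \partial_\xi^lG_S(w,\xi).
\]
The operator $T-L$ is bounded, smooth in $w$ and entire in $\zeta$. Hence
$LG_S$ is smooth in $(w,\xi)$, and \eqref{eq:hier} may be differentiated
in $\xi$. This shows that $TG^{(N)}-\Phi_S=O(|\eta|^{N+1})$ in $\E$,
locally uniformly in $\xi$. By \eqref{eq:resbound}, the $w$-derivatives of
$T^{-1}$ of order $k$ are $O(|\eta|^{-k-1})$. Therefore
$T^{-1}\Phi_S-G^{(N)}\to0$ as $\eta\to0$, together with all
$w$-derivatives of order less than $N$. So $G_S:D\to\E$ is continuous, and
it is holomorphic by Morera's theorem.

\medskip
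{\bf Step 2.} There are functions $F_A\in C^\infty((0,\infty)^m;\X)$,
$A\subset\{1,\dots,m\}$, with $F_\emptyset=\psi$ and
\begin{equation}\label{eq:eff}
  (L+w_A)F_A=\sum_{\emptyset\neq B\subset A}Y_BF_{A\setminus B},
\end{equation}
where $Y_{\{j\}}=Y_j$ and each $Y_B$ is a fixed linear combination of
letters.

\emph{Proof of Step 2.} Fix $\eta\in(0,\eta_0)$, and let $\xi\to\infty$
along a sequence on which all phases $e^{i\xi c_in_i\cdot\ell}$ converge.
Then $\gamma_S(\ell)$ and $e^{iK_S\cdot\ell}$ converge in $C^\infty(I^m)$.
We claim that every $G_S$ converges in $\E$, and that the limit is zero
for broken $S$. By induction $\Phi_S$ converges. For complete $S$ the
claim then follows from Lemma~\ref{lm:div}. For broken $S$ write
$T=L+T'+c\xi$, where $c=\sum_{i\in S}c_i\neq0$ and $T'$ is bounded,
together with its $w$-derivatives, uniformly in $\xi$. For $u\in D(L)$,
\[
  T^{-1}u=(c\xi)^{-1}\big(u-T^{-1}(L+T')u\big)\to0 .
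\]
By \eqref{eq:resbound}, $T^{-1}\to0$ uniformly in $w$ and uniformly on
compact subsets of $\X$. Thus $G_S\to0$ locally uniformly. Its derivatives
are treated in the same way, one order at a time, by differentiating
$TG_S=\Phi_S$. This proves the claim. In the limit of \eqref{eq:hier} for
$S=\I_A$, only the complete subsets of $S$ contribute.

By the choice of the $\eps_i$, $\gamma_{\I_j}(\ell)=0$ unless
$\ell=\pm e_{\mu_j}$. Since $1-e^{ia}=-e^{ia}(1-e^{-ia})$ and
$K_{\I_j}=0$, we have
$\gamma_{\I_j}(-\ell)=(-1)^{|\I_j|}\gamma_{\I_j}(\ell)$. Let
$\theta_j(w_j)$ be the limit of $\gamma_{\I_j}(e_{\mu_j})$. It has no
zeros, because for $i\in\I_j$ and $\ell=e_{\mu_j}$
\[
  \eps_i\cdot\ell\neq0,\qquad
  |1-e^{-iz_in_i\cdot\ell}|\geq|1-e^{\eta c_in_i\cdot\ell}|>0 .
\]
Write $Y_j=\sum_\ell y_j(\ell)U_\ell$. Then
$\gamma_{\I_j}(\ell)\to\theta_jy_j(\ell)$, and so
\[
  F_A=\prod_{j\in A}(J\theta_j)^{-1}\lim G_{\I_A},\qquad
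  Y_B=J^{1-|B|}\sum_\ell\prod_{j\in B}y_j(\ell)\,U_\ell
\]
satisfy \eqref{eq:eff} on $I^m$. The $Y_B$ do not depend on $I$. By the
injectivity in Lemma~\ref{lm:div}, the solutions for different $I$ fit
together.

\medskip
{\bf Step 3.} For all letters $Y_j$ and all $z_j$ with $\Rea z_j>0$,
\begin{equation}\label{eq:word}
  Y_mR(z_{m-1})Y_{m-1}\cdots R(z_1)Y_1\psi\in\X_+ .
\end{equation}

\emph{Proof of Step 3.} Call the vector in \eqref{eq:word} a word of
length $m$, and call $\psi$ the word of length zero. Suppose that all words
of length less than $m$ lie in $\X_+$, so that those of length $m$ are
defined. For $|A|<m$ the unique solution of \eqref{eq:eff} is obtained by
applying $R(w_A)$ to the right side. For $A=\{1,\dots,m\}$ the right side
is therefore $\sum_\pi M_\pi+\Phi'$, where $\pi$ runs over the
permutations of $A$,
\[
  M_\pi(w)=Y_{\pi(m)}R(w_{\pi(1)}+\dots+w_{\pi(m-1)})\,Y_{\pi(m-1)}
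  \cdots R(w_{\pi(1)})\,Y_{\pi(1)}\psi,
\]
and $\Phi'$ is a linear combination of shorter words. As
$\Phi'=(L+w_A)R(w_A)\Phi'$, the sum $\sum_\pi M_\pi$ lies in the range of
$L+w_A$.

Fix $s_0>0$ and $\ph\in C_0^\infty(s_0,\infty)$. For $p$ in the simplex
$\Delta=\{p\in(0,\infty)^m:\sum p_j=s_0\}$ put
\[
  N_\pi(p)=\int dt\,e^{itL}\int ds\,e^{its}\ph(s)\,
  M_\pi(p_1,\dots,p_{m-1},p_m+s-s_0).
\]
The double integral is bounded by a multiple of the $C^2$-norm of $M_\pi$
as a function of $s\in\supp\ph$. By \eqref{eq:shell}, $\sum_\pi N_\pi=0$
on $\Delta$.

Suppose that $\sum_{\pi\in\Pi}N_\pi=0$ on $\Delta$ for some set $\Pi$ of
permutations. Let $i\neq j$, and split $\Pi$ into $\Pi_+$ and $\Pi_-$
according to whether $i$ comes before or after $j$ in the list
$\pi(1),\dots,\pi(m)$. Given $p\in\Delta$, replace $p_i$ by $p_i+\zeta$
and $p_j$ by $p_j-\zeta$, and let $f_\pm(\zeta)$ be the resulting value of
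$\sum_{\Pi_\pm}N_\pi$. For $\pi\in\Pi_+$ the argument of each resolvent is
either unchanged or increased by $\zeta$. The second case occurs at least
once, and only for arguments that were at least $p_i$. By
Lemma~\ref{lm:res} and $R'=-R^2$, the function $f_+$ is holomorphic for
$\Rea\zeta>-p_i$ and is $O(1/|\zeta|)$ for $\Rea\zeta\geq0$. Likewise
$f_-$ is holomorphic for $\Rea\zeta<p_j$ and is $O(1/|\zeta|)$ for
$\Rea\zeta\leq0$. Since $f_+=-f_-$ on $(-p_i,p_j)$, Liouville's theorem
gives $f_\pm=0$. Thus both partial sums vanish on $\Delta$.

Repeating this for all pairs $i,j$ we obtain $N_{\rm id}=0$. Now
$M_{\rm id}$ does not depend on $w_m$. Hence
$\int\hat\ph(t)e^{itL}u\,dt=0$ for the word $u$ in \eqref{eq:word},
whenever $0<z_1<\dots<z_{m-1}<s_0$. By analyticity this holds for all
$z_j$ in the right half-plane. As $s_0$ and $\ph$ are arbitrary, Step~3 is
proved.

\medskip
To conclude, let $\Y'\subset\X_+$ be the closed span of the vectors
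$R(z)u$, where $u$ is a word and $\Rea z>0$. It contains all words, by
Lemma~\ref{lm:res}, and so it is invariant under the $U_\ell$. By the
resolvent identity it is invariant under all $R(z)$, and by continuity
under $(L+z)^{-1}$ for imaginary $z\neq0$. It is therefore invariant under
$e^{itL}=\text{s-}\lim_n(1-itL/n)^{-n}$. Hence $\Y\subset\Y'$.
\end{proof}

\section{Lattice Electrons Coupled to Quantized Radiation}\label{sec:qed}

Let $\h=\{f\in L^2(\R^3;\C^3):k\cdot f(k)=0\}$, let $\F=\F(\h)$ be the
bosonic Fock space over $\h$, and let $\H=\ell^2(\Z^d)\otimes\F$. We write
$\omega(k)=|k|$ and $H_f=\mathrm d\Gamma(\omega)$. The annihilation
operator $a(k)$ has three Cartesian components, and
$a(f)=\int\overline{f(k)}\cdot a(k)\,dk$. The Weyl operators
$W(f)=\exp(a^*(f)-a(f))$ satisfy
\begin{equation}\label{eq:weyl}
  a(k)W(f)=W(f)\big(a(k)+f(k)\big),\qquad
  W(f)W(f')=e^{-i\Ima\sprod{f}{f'}}W(f+f').
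\end{equation}
The position of the electron is denoted by $X$. The projections onto
$X=x$ and $|X|\leq R$ are $P_x$ and $\chi_R$.

Fix $\alpha>0$ and $0<\Lambda<\infty$. The vector potential is that of
\cite{G},
\[
  A(y)=\int_{|k|\leq\Lambda}|k|^{-1/2}
  \big(e^{ik\cdot y}a(k)+e^{-ik\cdot y}a^*(k)\big)\,dk .
\]
Its integral along the bond from $x$ to $x+\ell$ gives
$\exp(i\sqrt\alpha\int A\cdot dl)=W(g_{x,\ell})$, where
$g_{x,\ell}(k)=e^{-ik\cdot x}g_\ell(k)$ and
\begin{equation}\label{eq:g}
  g_\ell(k)=i\sqrt\alpha\,\frac{1_{\{|k|\leq\Lambda\}}}{|k|^{1/2}}
  \Big(\ell-\frac{k\cdot\ell}{|k|^2}k\Big)
  \int_0^1e^{-i\theta k\cdot\ell}\,d\theta .
\end{equation}
The Hamiltonian is
\begin{equation}\label{eq:ham}
  H=H_0-J\sum_{\ell\in\B}U_\ell,\qquad H_0=V(X)+H_f,\qquad
  U_\ell=\sum_x|x+\ell\rangle\langle x|\otimes W(g_{x,\ell}).
\end{equation}
The $U_\ell$ are unitary and $U_\ell^*=U_{-\ell}$. Our hypotheses are
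\begin{align*}
  &(H1)\qquad 0<2J\sqrt d<1,\\
  &(H2)\qquad V:\Z^d\to\R\text{ is bounded, and }V(\cdot+y)\neq V
  \text{ for all }y\in\Z^d\setminus\{0\}.
\end{align*}
Thus $H$ is a bounded perturbation of $H_f$. Let $E=\inf\sigma(H)$, and let
$E_\lambda(H)$ be the spectral projection for $(-\infty,\lambda]$. By
Lemma~\ref{lm:PF}, $\dim\ker(H-E)\leq1$. We put
$\rho_0(x)=\|P_x\Psi_0\|^2$ if there is a normalized ground state
$\Psi_0$, and $\rho_0=0$ otherwise.

\begin{theorem}[Absolute continuity]\label{thm:spec}
Assume (H1) and (H2). Then $H$ is purely absolutely continuous on the
orthogonal complement of $\ker(H-E)$.
\end{theorem}

\begin{theorem}[Relaxation or escape]\label{thm:dyn}
Assume (H1) and (H2). For every unit vector $\Psi\in\H$ there is a function
$p:[0,\infty)\to[0,1]$ such that
\[
  \lim_{t\to\infty}\Big(\|P_xe^{-itH}\Psi\|^2-p(t)\rho_0(x)\Big)=0
  \qquad\text{for all }x\in\Z^d .
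\]
\end{theorem}

\begin{corollary}[Absence of Anderson localization]\label{cor:random}
Assume (H1). Let $V$ be a random potential whose law is invariant under
the translations of $\Z^d$ and which satisfies (H2) almost surely. Then,
almost surely, $H$ has purely absolutely continuous spectrum and
\[
  \lim_{t\to\infty}\|\chi_Re^{-itH}\Psi\|=0
  \qquad\text{for all }\Psi\in\H\text{ and }R<\infty .
\]
\end{corollary}

\begin{proof}
The projection onto $\ker(H-E)$ is the strong limit of
$e^{-tH}/\|e^{-tH}\|$, so $\rho_0(x)$ is a measurable function of $V$. A
translation of $V$ is implemented by translating the electron and the
photons together. Hence the expectation of $\rho_0(x)$ does not depend on
$x$. Since $\sum_x\rho_0(x)\leq1$, it is zero. So there is almost surely
no ground state, and the two theorems give the result.
\end{proof}

\emph{Remarks.} (1) The corollary covers independent, identically
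distributed potentials with any bounded non-degenerate law. It also covers
the almost Mathieu potential with irrational frequency, for almost every
phase. The two theorems apply as well to every nonzero potential that
vanishes at infinity, at energies below and above the ionization
threshold.

(2) One may read \eqref{eq:ham} as the finite difference version, with
mesh $h$, of the spinless Hamiltonian of \cite{G} for one electron of mass
$m$. In lattice units $J=1/(2mh)$. Then (H1) says that the mesh exceeds
$\sqrt d$ reduced Compton wavelengths.

\section{Photon Amplitudes}\label{sec:proofs}

In this section we fix $v\in(2J\sqrt d,1)$ and a unit vector
$\Psi\in\Ran E_\lambda(H)$, and we write $\Psi_t=e^{-itH}\Psi$. By
Lemma~\ref{lm:field}, all norms $\|H_f^j\Psi_t\|$ are bounded in $t$.

We apply Theorem~\ref{thm:abs} in a space of trajectories. Let $\X_0$ be
the space of uniformly continuous $u:\R\to\H$ with
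$\sup_t\|(1+H_f)^{1/2}u(t)\|<\infty$. On it we use one of the seminorms
\begin{align*}
  {\rm(a)}\qquad&\|u\|_*=\sup_t\|u(t)\|,\\
  {\rm(b)}\qquad&\|u\|_*=\sup_R\,\limsup_{t\to+\infty}\|\chi_Ru(t)\|,\\
  {\rm(c)}\qquad&\|u\|_*^2=\sum_x\M\,\|P_xu(t)\|^2 .
\end{align*}
In case (a) we always assume that $\Psi\in\H_{\rm sing}(H)$. In case (c),
$\M$ denotes the limit, along a free ultrafilter, of the averages over
$t\in[t_n,t_n+T_n]$, where $t_n,T_n\to\infty$. Let $\X$ be the completion
of $\X_0$ modulo null vectors, and let $\psi\in\X$ be the class of
$t\mapsto\Psi_t$.

Suppose that $B$ is bounded on $\H$ and on $D(H_f^{1/2})$, and that
$\|\chi_RB(1-\chi_{R'})\|\to0$ as $R'\to\infty$ for each $R$. Then the
pointwise action of $B$ on $\X_0$ extends to $\X$, with norm at most
$\|B\|$. This applies to $U_\ell$, to bounded functions of $X$, to
$e^{isH_0}$, and by Lemma~\ref{lm:prop} to $e^{isH}$. Hence
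\[
  (e^{isL}u)(t)=e^{isH}u(t+s)
\]
defines a strongly continuous group of isometries of $\X$, and $L\psi=0$.
If $u$, $\dot u$ and $\ddot u$ are bounded in every $D(H_f^j)$, then
$Lu=Hu-i\dot u$. For real $K$,
\begin{equation}\label{eq:HK}
  H(K):=H_0-J\sum_\ell e^{iK\cdot\ell}U_\ell=e^{iK\cdot X}He^{-iK\cdot X}.
\end{equation}
By Duhamel's formula, $L(K)=e^{iK\cdot X}Le^{-iK\cdot X}$. So assumption
(i) holds.

To verify (ii), let $O=\{0<|k|<\Lambda\}$. We suppress the Cartesian
indices of $a(k)$ and $g_\ell(k)$. For $f\in C_0^\infty(O)$ and $y\in\R^3$
put
\[
  a[f]=\int f(k)a(k)\,dk,\qquad f_y(k)=e^{ik\cdot y}f(k),\qquad
  b[f]=\sum_xP_x\,a[f_x].
\]
The operator $b[f_y]$ annihilates a photon at position $y$ relative to the
electron. The next lemma uses asymptotic fields, whose construction
follows \cite{FGS}.

\begin{lemma}\label{lm:far}
For $f\in C_0^\infty(O)$ and all $N$,
$\|b[f_y]\psi\|_*\leq C_N(1+|y|)^{-N}$.
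\end{lemma}

\begin{proof}
By a partition of unity we may assume that $f$ is supported in a narrow
cone around a unit vector $n$, as in Lemma~\ref{lm:phase}. Let
$w_\ell(s,x)=\int fg_\ell\,e^{is|k|-ik\cdot x}dk$. By \eqref{eq:weyl}, on
$D(H_f^2)$,
\begin{equation}\label{eq:cook}
  \frac{d}{ds}\,e^{isH}a[e^{is\omega}f]e^{-isH}
  =iJ\sum_\ell e^{isH}U_\ell\,w_\ell(s,X)\,e^{-isH}.
\end{equation}
On $\Ran P_{x_0}$ the right side is integrable over $\R$. This follows from
Lemma~\ref{lm:prop} and from Lemma~\ref{lm:phase} with
$h=e^{-ik\cdot x_0}fg_\ell$ and $y=0$. By Lemma~\ref{lm:field} and density,
the limits
$a_\pm[f]=\lim_{s\to\pm\infty}e^{isH}a[e^{is\omega}f]e^{-isH}$ exist
strongly on $D(H_f^{1/2})$.

For $\Phi\in\Ran E_\lambda(H)$, Fatou's lemma and Plancherel's theorem in
the variable $|k|$ give
\[
  \int\|a_\pm[f]e^{-itH}\Phi\|^2dt
  \leq\sup_s\int\|a[e^{i(s-t)\omega}f]e^{-isH}\Phi\|^2dt
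  \leq C\sup_s\|H_f^{1/2}e^{-isH}\Phi\|^2\leq C'\|\Phi\|^2 .
\]
So the bounded operator $a_\pm[f]E_\lambda(H)$ is $H$-smooth in the sense
of Kato. Such an operator vanishes on $\H_{\rm sing}(H)$
\cite[Theorem~XIII.23]{RS4}. Thus $a_\pm[f]\Psi_t=0$ in case (a). In all
cases $a_\pm[f]\Psi_t\to0$, because this function of $t$ is square
integrable and uniformly continuous. The same holds with $f_{x+y}$ in
place of $f$.

Now integrate \eqref{eq:cook} for $f_{x+y}$, multiply by $P_x$, and sum
over $|x|\leq R$:
\begin{multline*}
  \chi_Rb[f_y]\Psi_t=\sum_{|x|\leq R}P_xa_\pm[f_{x+y}]\Psi_t\\
  -iJ\sum_\ell\int_0^{\pm\infty}\sum_{r\in\Z^d}w_\ell(s,r-y)
  \Big(\sum_{|x|\leq R}P_xe^{isH}U_\ell P_{x+r}\Big)\Psi_{t+s}\,ds .
\end{multline*}
The first sum is finite and does not contribute to the seminorm. The
operator in parentheses has norm at most
$\sup_x\|P_xe^{isH}P_{x+r+\ell}\|\leq e^{\kappa_0}\beta(s,r)$, by
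Lemma~\ref{lm:prop}. Choose the sign so that $\pm n\cdot y\geq0$. By
Lemma~\ref{lm:phase} the integral is $O((1+|y|)^{-N})$, uniformly in $R$
and $t$.
\end{proof}

\begin{lemma}\label{lm:amp}
Assumption (ii) holds. Consequently $\Y\subset\X_+$.
\end{lemma}

\begin{proof}
Let $S$ be a finite set of indices. In this proof
$K_S=\sum_{i\in S}k_i$ and $\Omega_S=\sum_{i\in S}|k_i|$. By
Lemma~\ref{lm:field},
\[
  \Gamma_S(k):\ t\mapsto e^{iK_S\cdot X}\prod_{i\in S}a(k_i)\,\Psi_t
\]
defines an $\X$-valued distribution on $O^S$ with values in $D(L)$.
Multiply it by $\prod_if(k_i)$, where $f\in C_0^\infty(O)$. The Fourier
transform of the product is $\prod_ib[f_{y_i}]\psi$. The factors
$b[f_{y_i}]$ commute with each other and with $\chi_R$. If $b$ is the
factor with the largest $|y_i|$ and $B$ is the product of the others, then
\[
  \|\chi_RBb\Psi_t\|^2\leq\|\chi_Rb\Psi_t\|\,\|B^*Bb\Psi_t\|
  \leq C\|\chi_Rb\Psi_t\|,
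\]
where $C$ is independent of $R$, $t$ and the $y_i$. By Lemma~\ref{lm:far}
the Fourier transform decreases rapidly in $\X$. Hence $\Gamma_S$ is a
smooth $\X$-valued function.

Let $b(k)=e^{ik\cdot X}a(k)$. Then $b(k)H_0=(H_0+|k|)b(k)$, and by
\eqref{eq:weyl}, $b(k)U_\ell=e^{ik\cdot\ell}U_\ell(b(k)+g_\ell(k))$.
Applying $\prod_{i\in S}b(k_i)$ to $i\dot\Psi_t=H\Psi_t$ we find
\begin{equation}\label{eq:pull}
  \big(L(K_S)+\Omega_S\big)\Gamma_S=J\sum_\ell e^{iK_S\cdot\ell}U_\ell
  \sum_{\emptyset\neq T\subset S}\ \prod_{i\in T}g_\ell(k_i)\,
  \Gamma_{S\setminus T}
\end{equation}
in the sense of distributions. Since all $\Gamma_S$ are smooth and $L$ is
closed, \eqref{eq:pull} holds pointwise. Put $k_i=z_in_i$, and contract
the $i$th Cartesian index with $\alpha^{-1/2}z_i^{3/2}\eps_i$. By
\eqref{eq:g} this turns $g_\ell(k_i)$ into $\gamma_{\{i\}}(\ell)$, and so
it turns \eqref{eq:pull} into \eqref{eq:hier}.
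\end{proof}

Next we find more operators that leave $\Y$ invariant. Let
$\nabla_\ell V=V(\cdot+\ell)-V$, and let
$\mathfrak C\subset\ell^\infty(\Z^d)$ be the unital $C^*$-algebra generated
by all translates of the functions $\nabla_\ell V$. If $\mathfrak C$ does
not separate $x$ from $x'$, then $V(x+\cdot)-V(x'+\cdot)$ is constant. The
constant is zero because $V$ is bounded, so $x=x'$ by (H2). It follows that
for each $x$ there are functions $\vartheta_j\in\mathfrak C$ with
\begin{equation}\label{eq:theta}
  0\leq\vartheta_j\leq1,\qquad\chi_j\big(\vartheta_j(X)-P_x\big)=0
  \qquad(j=1,2,\dots).
\end{equation}

\begin{lemma}\label{lm:inv}
The space $\Y$ is invariant under $\vartheta(X)$ for
$\vartheta\in\mathfrak C$, and under
$\sum_xP_xW(is\omega e^{it\omega}g_{x,\ell})$ for $s,t\in\R$ and
$\ell\in\B$.
\end{lemma}

\begin{proof}
The group $u\mapsto e^{isH_0}u(\cdot+s)$ has the generator
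$i(L+J\sum U_\ell)$. By its Dyson series it leaves $\Y$ invariant. Hence
so do the operators
\[
  U_\ell(t)=e^{itH_0}U_\ell e^{-itH_0}
  =\sum_x|x+\ell\rangle\langle x|\otimes
  e^{it\nabla_\ell V(x)}W(e^{it\omega}g_{x,\ell})
\]
and their adjoints $U_{-\ell}(t)$. By \eqref{eq:weyl}, the product
$\prod_{j=1}^NU_\ell(t_j)^*U_\ell(t_j+s/N)$ equals
\[
  e^{is\nabla_\ell V(X)}\sum_xP_xW\big(m_N(\omega)g_{x,\ell}\big),\qquad
  m_N(\omega)=(e^{is\omega/N}-1)\sum_{j=1}^Ne^{it_j\omega},
\]
up to a phase. The phase is a number, because $|g_{x,\ell}(k)|$ does not
depend on $x$. We have $|m_N|\leq|s|\omega$. If $t_j=j$, then $m_N\to0$
almost everywhere. If all $t_j=t$, then $m_N\to is\omega e^{it\omega}$. In
both cases the operators converge strongly on $\X$, by
\eqref{eq:weylcont}.

The first choice shows that $e^{is\nabla_\ell V(X)}$, and hence
$\nabla_\ell V(X)$, leaves $\Y$ invariant. Conjugation with the hopping
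operators yields the translates. The second choice now gives the Weyl
operators.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spec}]
It suffices to show that $H\Psi=E\Psi$ in case (a). Let $\mathfrak A$ be
the $*$-algebra on $\H$ generated by the $U_\ell$ and the operators in
Lemma~\ref{lm:inv}. For $B\in\mathfrak A$ we have $B\psi\in\X_+$.
Evaluated at time zero, this says that
\begin{equation}\label{eq:passive}
  \int\hat\ph(s)\,e^{isH}Be^{-isH}\Psi\,ds=0
  \qquad\text{for all }\ph\in C_0^\infty(0,\infty).
\end{equation}
By Kaplansky's density theorem, \eqref{eq:passive} extends to
$B\in\mathfrak A''$.

By \eqref{eq:theta}, $P_x\in\mathfrak A''$. Hence
$P_xW(f)\in\mathfrak A''$ for $f$ in the closed real span of the vectors
$i\omega e^{it\omega}g_{x,\ell}$, $t\in\R$. This span is the closed complex
span of the $e^{it\omega}g_{x,\ell}$. Indeed,
$t\mapsto\sprod{h}{i\omega e^{it\omega}g_{x,\ell}}$ is the Fourier
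transform of a measure on $(0,\infty)$, so its real part vanishes
identically only if the measure is zero. In particular
$|x+\ell\rangle\langle x|=U_\ell P_xW(-g_{x,\ell})\in\mathfrak A''$.

Let $\h_c$ be the closed complex span of all $e^{it\omega}g_{x,\ell}$, and
let $\H_c=\ell^2(\Z^d)\otimes\F(\h_c)$. Then
$\H=\H_c\otimes\F(\h_c^\perp)$ and $H=H_c\otimes1+1\otimes H_f$, with
$\inf\sigma(H_c)=E$. As the Fock representation is irreducible,
$\mathfrak A''$ contains $B_c\otimes1$ for every bounded $B_c$ on $\H_c$.

Take $B_c=|\xi\rangle\langle\xi'|$, where $\xi\neq0$ has $H_c$-spectral
support in $[E,E+\epsilon]$, and $\xi'$ has spectral support in
$[E+2\epsilon,E+1/\epsilon]$. If $\ph=1$ on $[\epsilon,1/\epsilon]$, the
left side of \eqref{eq:passive} is $2\pi(B_c\otimes1)\Psi$. Since $\xi'$
and $\epsilon>0$ are arbitrary,
$\Psi\in\ker(H_c-E)\otimes\F(\h_c^\perp)$. On this space
$H=E+1\otimes H_f$, and $H_f$ is absolutely continuous on the complement
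of the vacuum. As $\Psi$ is singular, $H\Psi=E\Psi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dyn}]
Let $\rho_t(x)=\|P_x\Psi_t\|^2$. We must show that $\rho_t$ approaches the
compact set $\{p\rho_0:0\leq p\leq1\}$ in the topology of pointwise
convergence. This property is preserved under norm limits of $\Psi$, so we
may keep the assumption $\Psi\in\Ran E_\lambda(H)$. Let $t_n\to\infty$ and
$\rho_{t_n}\to\rho$ pointwise. It suffices to prove that $\rho=p\rho_0$
for some $p\in[0,1]$.

\medskip
{\bf Step 1.} There are $T_n\to\infty$ such that $\M\,\rho_t(x)=\rho(x)$
for all $x$.

\emph{Proof of Step 1.} We use the seminorm (b). Let
$\ph\in C_0^\infty(0,\infty)$. By \eqref{eq:theta},
\begin{multline*}
  \Big\|\int\hat\ph(s)e^{isH}P_x\Psi_{t+s}\,ds\Big\|
  \leq\Big\|\chi_R\int\hat\ph(s)e^{isH}\vartheta_j(X)\Psi_{t+s}\,ds\Big\|\\
  +\int|\hat\ph(s)|\Big(\|\chi_Re^{isH}(1-\chi_j)\|
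  +\|(1-\chi_R)e^{isH}P_x\|\Big)ds .
\end{multline*}
The first term on the right tends to zero as $t\to\infty$, because
$\vartheta_j(X)\psi\in\X_+$. Then let $j\to\infty$ and $R\to\infty$, using
Lemma~\ref{lm:prop}. Taking the inner product with $\Psi_t$ we obtain
$\int\hat\ph(s)\rho_{t+s}(x)\,ds\to0$. By complex conjugation the same is
true for $\ph\in C_0^\infty(-\infty,0)$.

The functions $s\mapsto\rho_{t+s}(x)$ are uniformly bounded and uniformly
Lipschitz. By what we have shown, each of their locally uniform limits, as
$t\to\infty$, has a Fourier transform supported at the origin, and hence
is constant. So $\rho_{t+s}(x)-\rho_t(x)\to0$ locally uniformly in $s$,
and any sufficiently slowly increasing sequence $T_n$ will do.

\medskip
From now on we use the seminorm (c) with this choice of $\M$. Then $\X$ is
a Hilbert space, $L$ is self-adjoint, the $U_\ell$ are unitary, and
$\chi_R\to1$ strongly on $\X$. Let $\Gamma(k)$ be the one-photon amplitude
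from the proof of Lemma~\ref{lm:amp}.

\medskip
{\bf Step 2.} $\|\Gamma(k)\|_*\leq C/|k|$ for $k\in O$.

\emph{Proof of Step 2.} We derive this from an energy inequality; compare
\cite{HS}. By Lemma~\ref{lm:inv} and \eqref{eq:theta}, $\Y$ is invariant
under all $P_x$, and hence under $e^{ik\cdot X}$. Thus $\Y$ reduces
$L(k)$, and $L(k)\geq0$ on $\Y$ for all real $k$. By \eqref{eq:pull} and
\eqref{eq:g},
\begin{equation}\label{eq:one}
  (L(k)+|k|)\Gamma(k)=J\sum_\ell e^{ik\cdot\ell}g_\ell(k)U_\ell\psi
  =|k|^{-1/2}\Big(\sum_{\nu=1}^dc_\nu(k)D_\nu\psi+O(|k|)\Big),
\end{equation}
where $D_\nu=-iJ(U_{e_\nu}-U_{-e_\nu})$ and the $c_\nu$ are bounded. The
right side lies in $\Y$. If $\Gamma^\perp$ is the component of $\Gamma$ in
$\Y^\perp$, it follows that
$e^{-ik\cdot X}\Gamma^\perp(k)\in\ker(L+|k|)$. These vectors are continuous
in $k$ and orthogonal for different $|k|$, so they vanish. Hence
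$\Gamma(k)\in\Y$.

For $u\in\Y\cap D(L)$, expand the inequality
$\sprod{\psi+qu}{L(qe_\nu)(\psi+qu)}\geq0$ in $q\in\R$. There is no
constant term, so the linear term vanishes, and the quadratic term gives
\[
  \sprod{u}{Lu}+2\Rea\sprod{u}{D_\nu\psi}+J\geq0 .
\]
Replacing $u$ by its multiples we get
$|\sprod{u}{D_\nu\psi}|^2\leq J\sprod{u}{Lu}$. Let
$Z=\sprod{\Gamma(k)}{(L(k)+|k|)\Gamma(k)}$. Then
$Z\geq|k|\,\|\Gamma(k)\|_*^2$. Also $Z\geq\sprod{\Gamma(k)}{L\Gamma(k)}$,
because $\|L(k)-L\|\leq|k|$. So \eqref{eq:one} yields
$Z\leq C|k|^{-1/2}Z^{1/2}$, and the claim follows.

\medskip
Let $\h_\Lambda\subset\h$ consist of the functions supported in
$|k|\leq\Lambda$, and let
$\H_\Lambda=\ell^2(\Z^d)\otimes\F(\h_\Lambda)$. This subspace of $\H$
reduces $H$. Let $\mathfrak B$ be the span of the operators
$|x\rangle\langle y|\otimes W(f)$ with $f\in\mathfrak d$, where
$\mathfrak d\subset\h_\Lambda$ is defined in Appendix~\ref{app:est}.

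\medskip
{\bf Step 3.} There is an operator $\varrho\geq0$ on $\H_\Lambda$ with
$\Tr\varrho\leq1$ and
\begin{equation}\label{eq:normal}
  \Tr\varrho B=\M\sprod{\Psi_t}{B\Psi_t}\qquad(B\in\mathfrak B).
\end{equation}

\emph{Proof of Step 3.} This is a version of the criterion that a state
with finite particle number is normal \cite{DDR}. Choose orthonormal
$f_1,f_2,\ldots\in\h\cap C_0^\infty(O;\C^3)$ whose span is dense in
$\mathfrak d$. In $\X$ we have
$P_xa(f_j)\psi=\int e^{-ik\cdot x}\,\overline{f_j(k)}\cdot P_x\Gamma(k)\,dk$.
Bessel's inequality and Step~2 therefore give
\[
  \sum_j\nu_j\leq\int_O\|\Gamma(k)\|_*^2\,dk<\infty,\qquad
  \nu_j:=\|a(f_j)\psi\|_*^2 .
\]
Consider the reduced density operator of $\chi_R\Psi_t$ for the electron
and the modes $f_1,\dots,f_n$. Its mean photon number is bounded in $t$, so
it stays in a set that is compact in the trace norm. Let $\varrho_{R,n}$
be its mean under $\M$, tensored with the vacuum of the modes $f_j$,
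$j>n$.

We use that $\|\sigma-P\sigma P\|_1\leq2(\Tr\sigma(1-P))^{1/2}$ for a
projection $P$ and $\sigma\geq0$ with $\Tr\sigma\leq1$. Let $n'>n$, and
let $P$ project onto the vacuum of the modes $j>n$. Then
$\Tr\varrho_{R,n'}(1-P)\leq\sum_{j>n}\nu_j$. Resetting these modes to the
vacuum is a contraction in the trace norm. It fixes $P\varrho_{R,n'}P$ and
maps $\varrho_{R,n'}$ to $\varrho_{R,n}$. Hence
\[
  \|\varrho_{R,n'}-\varrho_{R,n}\|_1\leq4\Big(\sum_{j>n}\nu_j\Big)^{1/2},
\]
and $\varrho_R=\lim_n\varrho_{R,n}$ exists. Since
$\varrho_R=\chi_R\varrho_{R'}\chi_R$ for $R'>R$, and the traces are at most
one, $\varrho=\lim_R\varrho_R$ exists too. By construction,
\eqref{eq:normal} holds if $f$ is in the span of the $f_j$. Both sides are
continuous in $f\in\mathfrak d$, the right side by \eqref{eq:weylcont}.
This proves Step~3.

\medskip
For $B\in\mathfrak B$, expand $e^{isH}Be^{-isH}$ in the norm convergent
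Dyson series with respect to $H_0$. The integrands are multiple
commutators of $e^{isH_0}Be^{-isH_0}$ with operators $U_\ell(s_j)$, and
they belong to $\mathfrak B$. By \eqref{eq:weylcont}, their expectations
in $\Psi_t$ are continuous in the $s_j$, uniformly in $t$. So $\M$ commutes
with the integrals, and \eqref{eq:normal} holds for $e^{isH}Be^{-isH}$.
Since $\M$ is translation invariant,
$\Tr\varrho\,e^{isH}Be^{-isH}=\Tr\varrho B$.

The $*$-algebra $\mathfrak B$ acts irreducibly on $\H_\Lambda$, so
$\varrho$ commutes with $e^{isH}$. The eigenspaces of $\varrho$ for
nonzero eigenvalues have finite dimension, and hence are spanned by
eigenvectors of $H$. By Theorem~\ref{thm:spec} and Lemma~\ref{lm:PF},
$\varrho$ is $p$ times the projection onto $\ker(H-E)$, with
$0\leq p\leq1$. By Step~1 and \eqref{eq:normal},
$\rho(x)=\Tr\varrho P_x=p\rho_0(x)$.
\end{proof}

\appendix

\section{Auxiliary Estimates}\label{app:est}

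Let $\mathfrak d$ be the space of $f\in\h$ that are supported in
$|k|\leq\Lambda$ and have finite norm
$\|f\|_\omega=\|(1+\omega^{-1})^{1/2}f\|$. It contains all $g_{x,\ell}$,
with norms independent of $x$.

\begin{lemma}\label{lm:field}
For $f,f'\in\mathfrak d$ and $j\geq0$,
\begin{gather}
  \|(1+H_f)^ja^\#(f)\Phi\|\leq C_j\|f\|_\omega\|(1+H_f)^{j+1/2}\Phi\|,
  \notag\\
  \int|k_1|\cdots|k_n|\,\|(1+H_f)^ja(k_1)\cdots a(k_n)\Phi\|^2\,dk
  \leq\|(1+H_f)^{j+n/2}\Phi\|^2,\notag\\
  \|(W(f)-W(f'))\Phi\|\leq C(1+\|f\|)\,\|f-f'\|_\omega\,
  \|(1+H_f)^{1/2}\Phi\|.\label{eq:weylcont}
\end{gather}
The operators $U_\ell$ and $e^{isH}$ are bounded on $D(H_f^j)$, uniformly
in $s$.
\end{lemma}

\begin{proof}
The first two bounds are the usual consequences of
$a(k)H_f=(H_f+|k|)a(k)$ and
$\int|k|\,\|a(k)\Phi\|^2dk=\|H_f^{1/2}\Phi\|^2$. The third follows from the
first, from \eqref{eq:weyl}, and from
$\|(W(f)-1)\Phi\|\leq\|(a^*(f)-a(f))\Phi\|$. The identity
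\[
  W(f)^*H_fW(f)=H_f+a(\omega f)+a^*(\omega f)+\sprod{f}{\omega f}
\]
shows that $W(f)$, and hence $U_\ell$, is bounded on $D(H_f^j)$ for
integers $j$. By induction $D(H^j)=D(H_f^j)$, with equivalent norms. Other
values of $j$ follow by interpolation.
\end{proof}

The next lemma is a Combes--Thomas estimate. With $\kappa_0$ from
\eqref{eq:speed}, let
\[
  \beta(s,x)=\min\{1,\,e^{-\kappa_0(|x|-v|s|)}\}.
\]

\begin{lemma}\label{lm:prop}
$\|P_xe^{isH}P_{x'}\|\leq\beta(s,x-x')$ for all $s\in\R$ and
$x,x'\in\Z^d$.
\end{lemma}

\begin{proof}
By \eqref{eq:HK},
$e^{iK\cdot(x-x')}P_xe^{isH}P_{x'}=P_xe^{isH(K)}P_{x'}$ for real $K$, and
both sides are entire in $K$. By \eqref{eq:speed},
$\|e^{isH(i\kappa)}\|\leq e^{v\kappa_0|s|}$ for $|\kappa|=\kappa_0$. Choose
$\kappa$ in the direction of $x'-x$.
\end{proof}

\begin{lemma}\label{lm:phase}
Let $\delta=(1-v)/3$, let $n$ be a unit vector, and let
$h\in C_0^\infty(\R^3\setminus\{0\})$ be supported where
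$|k/|k|-n|\leq\delta$. Put $w(s,x)=\int h(k)e^{is|k|-ik\cdot x}dk$. If
$s\,n\cdot y\geq0$, then for all $N$
\[
  \sum_{x\in\Z^d}|w(s,x-y)|\,\beta(s,x)\leq C_N(1+|s|+|y|)^{-N}.
\]
\end{lemma}

\begin{proof}
Let $r=(s^2+|y|^2)^{1/2}$, so that $|sn+y|\geq r$. If
$|x|\leq(v+\delta)r$, the gradient $sk/|k|+y-x$ of the phase has length at
least $\delta r$ on $\supp h$, and its derivatives are $O(r)$. Integration
by parts gives $w(s,x-y)=O(r^{-N})$ for all $N$. If $|x|>(v+\delta)r$, then
$\beta(s,x)\leq e^{-\kappa_0\delta|x|}$, while $w$ is bounded.
\end{proof}

\section{Positivity in Fock Space}

The following argument is the lattice form of one due to Hiroshima
\cite{Hir}. It uses \cite[Theorem~XIII.44]{RS4}: if $e^{-tT}$ preserves
positivity and $\inf\sigma(T)$ is an eigenvalue, then this eigenvalue is
simple with a strictly positive eigenvector if and only if $e^{-tT}$
improves positivity for all $t>0$.

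\begin{lemma}\label{lm:PF}
If $J>0$ and $V$ is bounded, then $\dim\ker(H-E)\leq1$.
\end{lemma}

\begin{proof}
The conjugation $f(k)\mapsto-\overline{f(-k)}$ of $\h$ commutes with
$\omega$ and fixes every $g_{x,\ell}$. Represent $\F$ as the Gaussian
$L^2$-space in which the vacuum is $1$ and $a(f)+a^*(f)$ is a
multiplication operator for all $f$ fixed by this conjugation. There
$W(g_{x,\ell})$ is a translation multiplied by a positive density, so it
preserves positivity. The operator $e^{-tH_f}$ is the second quantization
of a real contraction, and hence preserves positivity
\cite[Section~I.4]{Simon}. It improves positivity by the quoted theorem.

Expand $e^{-tH}$ in powers of $J$. Each lattice path from $x$ to $y$
contributes to $P_ye^{-tH}P_x$ an operator that improves positivity on
$\F$. Hence $e^{-tH}$ improves positivity, and the quoted theorem gives
the result.
\end{proof}

\end{document}
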